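\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}

\title[GW theory of L-equivalent Calabi--Yau threefolds]{All genus Gromov--Witten theory of L-equivalent Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the summands of the all genus Gromov--Witten theory of a variety, and show that the count is additive on the Grothendieck ring of varieties. It follows that L-equivalent Calabi--Yau threefolds have the same theory, up to Givental's action and an identification of coefficient fields. Under two hypotheses on one of the threefolds, which we verify for a pair of genus one fibrations, the identification is an analytic continuation.
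\end{abstract}

\maketitle

\section{Introduction}

In \cite{KS}, Kuznetsov and Shinder call two complex varieties $X$ and $Y$ \emph{L-equivalent} if
\begin{equation}\label{Leq}
\LL^N\,([X]-[Y])=0\quad\text{in }K_0(\Var)
\end{equation}
for some $N$, where $\LL$ is the class of the affine line. Many pairs of non-birational Calabi--Yau threefolds are L-equivalent. Among them are the Grassmannian and Pfaffian threefolds \cite{Bo,Ma}, the pairs in \cite{KR}, and dual genus one fibrations with a $5$-section \cite{SZ,In,KSS}.

These pairs are also derived equivalent, and mirror symmetry predicts that they appear at two limit points of one mirror family. In every genus, the Gromov--Witten (GW) potential of $Y$ should then arise from those of $X$ by analytic continuation and a Feynman graph sum. This prediction underlies the higher genus computations in \cite{HK,KSS}.

In this paper we show that \eqref{Leq} by itself ties the two theories together. For a cohomological field theory $\Theta$ and a smooth projective variety $F$, we define the number $m_\Theta(F)$ of times $\Theta$ splits off the all genus GW theory of $F$. For a smooth projective $\CC^*$-variety $W$ whose fixed components $F$ lie at distinct levels, we prove the vanishing
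\begin{equation}\label{key}
\sum_F w_F\cdot m_\Theta(F)=0,
\end{equation}
where $w_F$ is the sum of the weights of the normal bundle of $F$. (See \S\ref{s22} and \S\ref{s31} for $m_\Theta$.) From it we deduce

\begin{theo}\label{main1}
The function $m_\Theta$ is additive on $K_0(\Var)/(\LL-1)$. Let $X$ and $Y$ be L-equivalent smooth projective varieties with nef canonical classes. Then their generic GW theories differ by a Givental transformation and a rescaling, once their coefficient fields are suitably embedded in a common field.
\end{theo}

For threefolds we can be more precise. Let $X$ be a Calabi--Yau threefold, that is, a smooth projective threefold with trivial canonical bundle and $b_1=0$. Let $\rho=b_2(X)$, $V_p=H^{2p}(X)$ and $V=\oplus_pV_p$. Let
$$\Omega^X_{g,n}=\sum_\beta Q^\beta\,\Omega^X_{g,n,\beta}:V^{\otimes n}\longrightarrow H^*(\Mbar_{g,n})\otimes k_X$$
be its GW classes, where $k_X$ is the fraction field of the Novikov ring. Give $V$ the skew form $\langle a,b\rangle=(-1)^p\int ab$ for $a\in V_p$. Let $G$ be the group of $R\in GL(V)$ that fix $1$, map $V_p$ into $V_0\oplus\cdots\oplus V_p$, and preserve the skew form up to a scalar. It acts on the classes by a finite graph sum $\Omega\mapsto R^*\Omega$ (see \S\ref{s51}). This is Givental's form of the Feynman rule of \cite{BCOV}.

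\begin{theo}\label{main2}
Let $X$ and $Y$ be L-equivalent Calabi--Yau threefolds. Then $b_2(X)=b_2(Y)$. Identify the two spaces $V$ by a graded isometry preserving $1$. There are $\CC$-embeddings of $k_X$ and $k_Y$ in a field $K$, and an $R\in G(K)$, such that
$$\Omega^Y_{g,n}=(R^*\Omega^X)_{g,n}\quad\text{for all }g,n.$$
\end{theo}

The embeddings need not respect the $Q$-adic topologies. To make them analytic we use two hypotheses. We call $X$ \emph{non-degenerate} if the classes $\beta$ with non-zero genus zero invariant $N_{0,\beta}$ span $H_2(X,\QQ)$. We call $X$ \emph{algebraic} if, over some extension of $k_X$, the $G$-orbit of $\Omega^X$ has a member whose coefficients lie in a finitely generated field of transcendence degree at most $\rho$ over $\CC$. This is a weak form of the prediction of \cite{BCOV} that the holomorphic ambiguities are rational functions.

\begin{theo}\label{main3}
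Let $X$ and $Y$ be L-equivalent Calabi--Yau threefolds, with $X$ non-degenerate and algebraic. Then all $\Omega^X_{g,n}$ and $\Omega^Y_{g,n}$ converge near $Q=0$. There are a smooth variety $B$ of dimension $\rho$, and classes $\Lambda_{g,n}$ with coefficients in $\CC(B)$, with the following properties.
\begin{enumerate}
\item For $Z=X,Y$ there are an open set $U_Z\subset(\CC^*)^\rho$ adherent to $Q=0$, a local biholomorphism $\pi_Z:U_Z\to B$, and a holomorphic $R_Z:U_Z\to G$, such that $R_Z^*\Omega^Z=\Lambda\circ\pi_Z$ as meromorphic functions.
\item The functions $\log Q_i$ and $R_Z$ continue meromorphically along every path in $B$.
\end{enumerate}
Hence $\Omega^X$ continues analytically to a $G$-transform of $\Omega^Y$, in all genera at once.
\end{theo}

No hypothesis is made on $Y$. For $X$ we have the following criterion.

\begin{theo}\label{main4}
Let $X$ be a non-degenerate Calabi--Yau threefold, cut out transversally in a smooth projective variety by a section of a bundle $\cE$ of rank at least two. If $\cE(-H)$ is globally generated for some ample divisor $H$, then $X$ is algebraic.
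\end{theo}

\begin{coro}\label{five}
Theorem \ref{main2} applies to all the dual pairs of Calabi--Yau genus one fibrations of \S\ref{s55}. Theorem \ref{main3} applies to the pair of Picard number two in which $X$ is a general complete intersection of degrees $(1,0)^2,(1,1)^3$ in $\Gr(2,5)\times\PP^2$.
\end{coro}

The theorems do not reach derived equivalent pairs whose classes differ in $K_0(\Var)/(\LL-1)$. For a general L-equivalent pair we prove only the algebraic statement, Theorem \ref{main2}.

\smallskip
In genus zero, the Grassmannian and Pfaffian threefolds were compared by R\o dland \cite{Ro} and Tj\o tta \cite{Tj}, through their Picard--Fuchs equation. Iritani \cite{Ir2} and Iritani--Koto \cite{IK} decomposed the quantum connections of blow-ups and projective bundles. Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} built their theory of atoms on these results. Our $m_\Theta$ is an all genus analogue of the multiplicity of an atom. The two master spaces in \S\ref{s42}, and the use of shift operators on them, come from \cite{Ir2,IK}.

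In higher genus, the graph sum form of localization is due to Givental \cite{Gi1} for isolated fixed points; see \cite{CGT} for toric bundles. Lee--Yun \cite{LY} prove blow-up formulas under positivity conditions. Chang--Li--Li--Liu \cite{CLLL} placed the quintic as a fixed locus of a master space, and Chang--Guo--Li \cite{CGL} derived finite generation from the polynomiality of such a theory. We use this device in the proof of Theorem \ref{main4}. None of our proofs uses a mirror theorem.

\smallskip
Here is the plan. In \S2 we study summands of cohomological field theories. In \S3 we express the equivariant theory of $W$ through the theories of its fixed components. In \S4 we prove \eqref{key} and Theorem \ref{main1}. The results on threefolds are proved in \S5.

\section{Summands of cohomological field theories}

This section is purely algebraic. All fields contain $\CC$, all field embeddings are $\CC$-linear, and degrees are complex degrees.

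\subsection{Theories and graph sums}

A \emph{theory} over a field $K$ consists of a finite dimensional super vector space $V$, an even non-degenerate pairing $\eta$, and even $S_n$-equivariant maps
$$\Omega_{g,n}:V^{\otimes n}\to H^*(\Mbar_{g,n},K),\qquad 2g-2+n>0,$$
satisfying the two splitting axioms. We require that the algebra defined by $\eta(ab,c)=\Omega_{0,3}(a,b,c)$ have a unit $1$. We impose no axiom on forgetting a marking. The degree zero part of $\Omega_{0,n}(a_1,\dots,a_n)$ is $\eta(a_1\cdots a_n,1)$. For $c\in K^*$, the theory $c\cdot\Omega$ has pairing $c\eta$ and classes $c^{1-g}\Omega_{g,n}$.

Let $R=\sum R_kz^k:V'\to V[[z]]$ be even, and let $U\in V^{\otimes2}[[z,w]]$ be even and symmetric. We write $(R,U)^*\Omega$ for the sum over stable graphs that places $\Omega$ at the vertices, $R(\psi)a_i$ at the legs and $U(\psi,\psi')$ at the edges.

Let $\eta'$ be a pairing on $V'$. We call $R$ \emph{symplectic} if $R_0$ is invertible and $\eta(R(z)a,R(-z)b)=\eta'(a,b)$. In this case we put
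$$U_R=\frac{\eta^{-1}-(R(z)\otimes R(w))\,\eta'^{-1}}{z+w},\qquad R^*\Omega=(R,U_R)^*\Omega .$$
This is Givental's action without translation. By \cite[\S2]{PPZ}, $R^*\Omega$ is a theory and $(RR')^*=R'^*R^*$. The map $R_0$ is an isomorphism of algebras.

We write $\Omega'\simeq\Omega$ if $\Omega'=R^*\Omega$ for a symplectic $R$, and $\Omega'\sim\Omega$ if $\Omega'\simeq c\cdot\Omega$ for some $c$. Two theories over possibly different fields are \emph{conjugate} if they satisfy $\sim$ after the two fields are embedded in a common one. Since field extensions can be amalgamated, this is an equivalence relation.

\begin{lemm}\label{auto}
Let $\Omega$ be a theory and let $R_0$ be invertible. If $\Omega'=(R,U)^*\Omega$ is a theory for a pairing $\eta'$, then $R$ is symplectic and $U=U_R$.
\end{lemm}

\begin{proof}
Restrict $\Omega'_{0,2n}$ to the divisor $\Mbar_{0,n+1}\times\Mbar_{0,n+1}$. Graphs containing the corresponding edge contribute through the normal class $-\psi-\psi'$. The others contribute through the splitting axiom for $\Omega$. So the restriction is a product of two graph sums, contracted at the node by $\eta^{-1}-(z+w)U$, with $z=\psi$ and $w=\psi'$. By the splitting axiom for $\Omega'$, it is also the same product contracted by $(R(z)\otimes R(w))\eta'^{-1}$.

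Suppose the two tensors differ, and let $\sum E_{kl}z^kw^l$ be the part of lowest degree of their difference. Choose the inputs so that their images under $R_0$ are $a,1,\dots,1$ on one side and $b,1,\dots,1$ on the other. In lowest degree we get $\sum\psi^k\psi'^{\,l}\,\eta^{\otimes2}(E_{kl},a\otimes b)=0$. For large $n$ the classes $\psi^k\psi'^{\,l}$ are independent, so all $E_{kl}$ vanish, a contradiction. Setting $w=-z$ in the equality of the two tensors shows that $R$ is symplectic.
\end{proof}

\subsection{Counting summands}\label{s22}

\begin{lemm}\label{refine}
Let the algebra of $\Omega$ be a sum of ideals $I_1\oplus I_2\oplus I_3$. Suppose that $\Omega$ is a direct sum for $(I_1\oplus I_2)\oplus I_3$, and that $R^*\Omega$ is a direct sum for $I_1\oplus(I_2\oplus I_3)$, where $R$ is symplectic and $R_0=1$. Then $R=R'R''$, where $R'$ and $R''$ are symplectic and preserve the first and the second decomposition respectively.
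\end{lemm}

\begin{proof}
Suppose that $R=R'CR''$, with $R',R''$ of the stated kind and $C=1+z^kr+O(z^{k+1})$. This holds for $k=1$. Then $\Omega'=R'^*\Omega$ is a direct sum for the first decomposition, and $C^*\Omega'$ is one for the second.

Take $a\in I_1$, $b\in I_3$ and $n\ge k+3$, and let $e$ be the unit of $I_3$. Both $\Omega'_{0,n}$ and $(C^*\Omega')_{0,n}$ vanish on $(a,b,e,\dots,e)$. The degree $k$ part of their difference is linear in $r$, and involves only the degree zero part of $\Omega'$. A term is zero whenever $a$ and an unmodified input from $I_3$ lie on one vertex. This removes the edge terms, and the leg terms other than the first. What remains is $\psi_1^k\,\eta(ra,b)$, so $\eta(ra,b)=0$.

Since $r$ is self-adjoint or skew-adjoint, both of its blocks between $I_1$ and $I_3$ vanish. Thus $r=r'+r''$, where $r'$ and $r''$ have the same adjointness and preserve the two decompositions. Replacing $R'$ by $R'e^{z^kr'}$ and $R''$ by $e^{z^kr''}R''$ increases $k$. The process converges $z$-adically.
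\end{proof}

Let $e$ be a primitive idempotent of the algebra of $\Omega$ over $\bar K$. We say that $e$ \emph{carries} a theory $\Theta'$ if, over some extension of $\bar K$, we have $\Omega\simeq\Theta'\oplus\Theta''$ with $e$ corresponding to the unit of $\Theta'$.

\begin{defi}
For a theory $\Theta$, let $m_\Theta(\Omega)$ be the number of primitive idempotents of $\Omega$ that carry a theory conjugate to $\Theta$.
\end{defi}

This number depends only on the conjugacy class of $\Omega$.

\begin{coro}\label{add}
The theory carried by $e$ is unique up to $\simeq$ and field extension. Moreover $m_\Theta(\Omega_1\oplus\Omega_2)=m_\Theta(\Omega_1)+m_\Theta(\Omega_2)$.
\end{coro}

\begin{proof}
Uniqueness is Lemma \ref{refine} with $I_2=0$. Let $e$ lie in $\Omega_1$. If $e$ carries $\Theta'$ in $\Omega_1$, it clearly does so in $\Omega=\Omega_1\oplus\Omega_2$. Conversely, suppose it does so in $\Omega$, through an $R$ which we may take to have $R_0=1$. Apply Lemma \ref{refine} with $I_1=eV$ and with $I_3$ the space of $\Omega_2$. Then $R'^*\Omega$ is a direct sum for both decompositions, and $R''$ identifies its $I_1$-part with $\Theta'$. So $e$ carries $\Theta'$ in $\Omega_1$.
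\end{proof}

\section{Torus localization, part 1}

In this section we relate the equivariant theory of a $\CC^*$-variety to the ordinary theories of its fixed components.

\subsection{The generic theory of a variety}\label{s31}

Let $F$ be smooth and projective. Let $t(z)=\sum_{k\ge0}t_kz^k$, where $t_k=\sum_\alpha t_k^\alpha\phi_\alpha$ and the $\phi_\alpha$ form a homogeneous basis of the even cohomology. Define
$$\Omega^{F,t}_{g,n}(a_1,\dots,a_n)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,
\mathrm{st}_*\Bigl(\prod_{i\le n}\ev_i^*a_i\prod_{j>n}\ev_j^*t(\psi_j)\cap[\Mbar_{g,n+m}(F,\beta)]^{\mathrm{vir}}\Bigr),$$
where $\mathrm{st}$ is the map to $\Mbar_{g,n}$, and $\beta$ is taken modulo torsion. We complete with $t_k^\alpha$ of order $k+1$. The splitting axioms hold for the Poincar\'e pairing. Multiplication by the class $1$ is invertible, so the algebra has a unit.

We call this theory, over the fraction field of $\CC[[Q,t]]$, the \emph{generic theory} of $F$. We let $m_\Theta(F)$ be the value of $m_\Theta$ on it.

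We will use the relation of Dijkgraaf--Witten \cite{DW}. It says that the genus zero two-point functions at $t$ equal those at a primary point $\tau(t)=t_0+\cdots$. Differentiating in $t_0$ gives:
\begin{equation}\label{DW}
\text{the multiplication operators of $\Omega^{F,t}$ are the operators $a\star_{\tau(t)}$.}
\end{equation}
The same holds equivariantly.

The \emph{excess} of the variable $t_k^\alpha$ is $k+\deg\phi_\alpha-1$. Only finitely many variables have excess $\le0$. They are the components of $t_0$ in $H^0\oplus H^2$ and the component of $t_1$ in $H^0$.

\begin{lemm}\label{generic}
Let $\omega$ be an ample class, $\Bbbk$ a field, and $\chi$ a character of $H_2(F)$ modulo torsion with values in $\Bbbk^*$. In $\Omega^{F,t}$ substitute
$$Q^\beta\mapsto\chi(\beta)q^{\omega\cdot\beta},\qquad t\mapsto T+\ell(t')+O(t'^{\,2})+O(q),$$
with coefficients in $\Bbbk[[q,t']]$. Suppose that the constant $T$ has only components of positive excess, and that the components of $\ell(t')$ are independent linear forms in $t'$. Then the resulting theory is conjugate to the generic one.
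\end{lemm}

\begin{proof}
Let $f=\sum Q^\beta f_\beta(t)$ be a polynomial over $\CC$ in the coefficients of $\Omega^{F,t}$. For dimension reasons, $f_\beta$ is a power series in the variables of excess $\le0$, whose coefficients are polynomials in the other variables. So the substitution is defined. We must show that it sends $f\ne0$ to a non-zero series.

By the divisor equation, $f_\beta$ is an eigenvector of the vector field $\dot t=D-[Dt/z]_+$, with eigenvalue $D\cdot\beta$, for every $D\in H^2(F)$. So the non-zero $f_\beta$ are linearly independent. Let $d$ be the least value of $\omega\cdot\beta$ with $f_\beta\neq0$. Then $h=\sum_{\omega\cdot\beta=d}\chi(\beta)f_\beta$ is non-zero. Translation by $T$ is an automorphism of the ring just described, so $h(T+\,\cdot\,)\ne0$. Its homogeneous part of lowest degree is a non-zero polynomial, and it stays non-zero on $\ell(t')$. Hence the coefficient of $q^d$ in the image of $f$ is non-zero.
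\end{proof}

\subsection{The graph sum}

Let $\CC^*$ act on a smooth projective $W$, with equivariant parameter $\lambda$. We define $\Omega^{W,t}$ equivariantly, using a $\CC[\lambda]$-basis of the even equivariant cohomology. Its coefficients lie in $\CC[\lambda][[Q,t]]$.

Let $F$ be a fixed component with normal bundle $N$. The twisted theory $\Omega^{F,N,t}$ is defined by inserting $1/e(R\pi_*f^*N)$. Its pairing is $\int_Fab/e(N)$.

\begin{prop}\label{loc}
Over $\CC(\lambda)[[Q,t]]$ we have
$$\Omega^{W,t}=R^*\bigoplus_F\Omega^{F,N,t_F},$$
where $t_F=t|_F+O(Q)$, and $R$ is symplectic and reduces to restriction modulo $(Q,t)$. Curve classes of $F$ are pushed forward to $W$.
\end{prop}

\begin{proof}
We apply the virtual localization formula \cite{GP}. In a fixed stable map, call a maximal connected subcurve mapped into the fixed locus a \emph{vertex}. There is at least one, since $2g-2+n>0$. The rest of the curve is a disjoint union of chains of rational curves. Each of these curves covers an orbit closure, and has special points only at its two ends.

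A node joining a chain to a vertex has non-zero smoothing weight, so it persists in fixed deformations. Hence the fixed locus is a union, indexed by graphs and divided by their automorphisms, of fiber products over the $F$. The factors are spaces $\Mbar_{g_v,n_v}(F,\beta_v)$ and spaces of chains. The latter are open and closed in the fixed loci of $\Mbar_{0,k}(W,\beta')$, $k\le2$.

By the normalization sequence, the virtual class is the diagonal pullback of the product of the virtual classes. The inverse Euler class of the virtual normal bundle is the product of:
\begin{itemize}
\item $1/e(R\pi_*f^*N)$ for each vertex;
\item the inverse Euler class of the virtual normal bundle of each chain;
\item $e(N)/(-\psi-\psi')$ for each joining node, where $\psi'$ is on the chain and has non-zero weight.
\end{itemize}
Insert the K\"unneth decomposition of the diagonals, and integrate over the spaces of chains. Each chain becomes a tensor of order $O(Q)$. It is a power series in the $\psi$-classes of the adjacent vertices, and does not depend on the rest of the graph.

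So $\Omega^{W,t}_{g,n}$ is a sum over graphs, not necessarily stable, with twisted descendant classes at the vertices. We \emph{collapse} this sum in two steps.

(a) Forget the legs carrying $t$, and stabilize the graph. This removes rational trees, and rational strings of vertices with trees attached. Let $t_F(z)$ be the sum of all trees that can be attached at one point of a vertex over $F$, including the single leg $t|_F$. The sum of all strings ending in a marking is a leg tensor. The sum of all strings joining two surviving vertices is an edge tensor. Each order in $(Q,t)$ receives finitely many terms. We obtain a sum over stable graphs, whose vertices are descendant classes with any number of extra markings carrying $t_F$.

(b) At a half-edge of a surviving vertex, $\psi-\mathrm{st}^*\psi$ is the divisor on which that marking lies on a contracted component. As in \cite{KM}, repeated use of this replaces a descendant input $f(\psi)$ by the ancestor input $[\mathcal Sf]_+(\mathrm{st}^*\psi)$. Here $\mathcal S$ is $1$ plus the genus zero two-point descendant series at $t_F$. For dimension reasons it is a polynomial in $1/z$ at each order in $(Q,t)$. We absorb it into the leg and edge tensors.

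The result is $\Omega^{W,t}=(R,U)^*\bigoplus\Omega^{F,N,t_F}$, where $R$ is restriction modulo $(Q,t)$. Lemma \ref{auto} finishes the proof.
\end{proof}

\subsection{Removing the twist}

The next statement is the quantum Riemann--Roch theorem of \cite{CG}, in the form we need.

\begin{prop}\label{qrr}
Over $\CC(\lambda)[[Q,t]]$ we have $\Omega^{F,N,t}\simeq c\cdot\Omega^{F,t'}$, where on the right $Q^\beta$ is multiplied by a character $\chi(\beta)$, and
$$t'=T+\ell(t)+O(t^2)+O(Q).$$
Here $T$ has only components of positive excess, and $\ell$ is invertible.
\end{prop}

\begin{proof}
Write $N=\oplus N_w$ by weights. Then
$$\frac1{e(R\pi_*f^*N)}=c^{1-g}\chi(\beta)\exp\sum_w\sum_{k\ge1}\frac{(-1)^k(k-1)!}{(w\lambda)^k}\,\mathrm{ch}_k(R\pi_*f^*N_w),$$
with $c=\prod(w\lambda)^{-\operatorname{rk}N_w}$ and $\chi(\beta)=\prod(w\lambda)^{-c_1(N_w)\cdot\beta}$.

By the Grothendieck--Riemann--Roch computation of \cite{CG}, the exponent is a sum of three kinds of terms: a class $\kappa_a=\pi_*(\ev^*a(\psi))$ from the universal curve, a series in $\psi_i$ at each marking, and a series in the two $\psi$-classes pushed forward from the nodes. The series do not depend on $(g,n,\beta)$. Every term of $a(z)=\sum a_kz^k$ has total degree at least $2$ in $z$ and $H^*(F)$. The exponential is therefore a sum over graphs of stable maps. It has $e^{\kappa_a}$ at each vertex, an invertible series $b(\psi)$ at each leg, and a fixed tensor at each edge.

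Apply step (a) above. The sum of trees is $t^\flat=bt+O(t^2)+O(Q)$. At a surviving vertex we now remove $e^{\kappa_a}$. The usual formula for pushing forward monomials in $\psi$ replaces $e^{\kappa_{a-a_0}}$ by extra markings carrying $z(1-e^{-(a-a_0)/z})$. Next, multiplying by $\kappa_{a_0}$ amounts to adding a marking that carries $a_0$, and subtracting the terms in which one input $f$ is replaced by $[a_0f/z]_+$. This follows from the comparison of $\psi$-classes under $\pi$. Integrating this flow, every input $f$ becomes $[e^{-a_0/z}f]_+$, and the extra markings carry
$$t'=\bigl[z(1-e^{-a/z})\bigr]_++\bigl[e^{-a_0/z}t^\flat\bigr]_+ .$$
This has the stated form.

Now apply step (b). Modulo $(Q,t)$, the resulting $R_0$ is the identity plus terms that raise the cohomological degree. So it is invertible, and Lemma \ref{auto} applies.
\end{proof}

\section{Torus localization, part 2}

In this section we use that $\Omega^{W,t}$ has no poles in $\lambda$, although its summands in Proposition \ref{loc} do.

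\subsection{The vanishing}

\begin{theo}\label{recip}
Suppose that an equivariant ample class $\omega$ on $W$ has distinct weights on distinct fixed components. Then \eqref{key} holds for every $\Theta$.
\end{theo}

We set $Q^\beta=q^{\omega\cdot\beta}$ and $A=\CC[\lambda][[q,t]]$. The order in $(q,t)$ is a valuation on $\CC(\lambda)[[q,t]]$. We extend it to an algebraic closure of the fraction field. Let $e_F$ be the idempotent of the summand of $F$ in Proposition \ref{loc}.

\begin{lemm}\label{seidel}
There are operators $S$ and $S'$ with entries in $A$, commuting with each other and with the multiplications of $\Omega^{W,t}$, such that $SS'$ is a power of $q$. Every eigenvalue of $S$ on the image of $e_F$ has the form
$$q^{\sigma_F}\bigl(c_F\lambda^{w_F}+\text{\rm terms of positive valuation}\bigr),\qquad c_F\in\CC^* .$$
\end{lemm}

\begin{proof}
We use the following facts from \cite[Theorem 3.14, Corollaries 3.15, 3.16]{Ir1}. The action and its inverse define shift operators $\mathbb S(\tau)$ and $\mathbb S'(\tau)$, whose matrices have entries in $\CC[\lambda,z][[q,\tau]]$. They commute with each other and with the quantum connection, and their product is a power of $q$. In the basis of the fixed components, the matrix of $\mathbb S$ is
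$$M(\lambda)^{-1}\,\Delta\,M(\lambda-z).$$
Here $M$ is the fundamental solution. Its coefficients are rational in $(\lambda,z)$, and
$$zq\partial_qM=M\circ(\omega\star_\tau)-(\omega\cup)\circ M,\qquad M|_{q=0}=e^{\tau/z}.$$
The matrix $\Delta$ is block diagonal. Its block at $F$ is regular at $z=0$, with value $q^{\sigma_F}\prod_we(N_w)^w$ there.

Let $S$ and $S'$ be the limits at $z=0$, evaluated at $\tau=\tau(t)$. By \eqref{DW} they have the first stated properties.

We expand everything at $z=0$. By the hypothesis on $\omega$, the operator $dz+\operatorname{ad}(\omega\cup)$ is invertible over $\CC(\lambda)[[z]]$ on off-diagonal blocks, for every integer $d$. So, order by order in $q$, we can find $P=1+O(q)$, regular at $z=0$, such that $P(\omega\star_\tau)P^{-1}-z(q\partial_qP)P^{-1}$ is block diagonal. Then $M'=MP^{-1}$ solves a block diagonal equation with a block diagonal initial value. By induction on the order in $q$, it is block diagonal.

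Hence the matrix $P(\lambda)\,\mathbb S\,P(\lambda-z)^{-1}=M'(\lambda)^{-1}\Delta M'(\lambda-z)$ is block diagonal. It is regular at $z=0$, where its block at $F$ equals
$$q^{\sigma_F}\Bigl(\prod_we(N_w)^w+O(q,\tau)\Bigr).$$
The class $\prod_we(N_w)^w$ is $c_F\lambda^{w_F}$ plus a nilpotent class.

It remains to identify these blocks with the images of the $e_F$. Both are obtained by grouping the generalized eigenspaces of $\omega\star_\tau$ according to the eigenvalue modulo $(q,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recip}]
Let $\varepsilon$ be the sum of the primitive idempotents of $\Omega^{W,t}$ that carry a theory conjugate to $\Theta$. If $e$ carries $\Theta'$, then a Galois conjugate $\sigma(e)$ over $\operatorname{Frac}A$ carries $\sigma(\Theta')$, which is conjugate to $\Theta'$. So $\varepsilon$ is defined over $\operatorname{Frac}A$.

By Propositions \ref{loc} and \ref{qrr} and Lemma \ref{generic}, the summand of $F$ is conjugate to the generic theory of $F$. By Corollary \ref{add}, the image of $\varepsilon e_F$ has dimension $d\cdot m_\Theta(F)$, where $d$ is the total dimension of the space of $\Theta$.

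Let $f$ and $f'$ be the ordinary determinants of $S$ and $S'$ on the image of $\varepsilon$. By Lemma \ref{seidel}, the leading form of $f$ is a non-zero constant times $q^j\lambda^\nu$, where
$$\nu=d\sum_Fw_F\,m_\Theta(F).$$
Now $f$ lies in $\operatorname{Frac}A$. It is integral over $A$, being a product of eigenvalues of $S$. So some non-zero $h\in A$ satisfies $hf^k\in A$ for all $k\ge0$. Leading forms of elements of $A$ are polynomial in $\lambda$, and therefore $\nu\ge0$. Since $ff'$ is a power of $q$, the same argument for $f'$ gives $\nu\le0$.
\end{proof}

\subsection{Blow-ups}\label{s42}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $N$ be a bundle of rank $r$ on a connected smooth projective $Z$. Scaling $N$ gives an action on $\PP(N\oplus\cO)$. The fixed components are $Z$ and $\PP(N)$, with $w=r$ and $w=-1$. Thus
\begin{equation}\label{pb}
m_\Theta(\PP(N))=r\,m_\Theta(Z).
\end{equation}
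Now let $Z\subset F$ have codimension $r$, and let $W$ be the blow-up of $F\times\PP^1$ along $Z\times0$. The fixed components are $\mathrm{Bl}_ZF$, $Z$ and $F$, with $w=1$, $1-r$ and $-1$. Thus
\begin{equation}\label{bl}
m_\Theta(\mathrm{Bl}_ZF)=m_\Theta(F)+(r-1)\,m_\Theta(Z).
\end{equation}
In both cases any two fixed components are joined by an orbit, so the hypothesis of Theorem \ref{recip} holds.

By Bittner's theorem \cite{Bi}, the group $K_0(\Var)$ is generated by smooth projective varieties, subject to the relations $[\mathrm{Bl}_ZF]-[\PP(N_Z)]=[F]-[Z]$. By \eqref{pb} and \eqref{bl}, $m_\Theta$ extends to a homomorphism $K_0(\Var)\to\mathbb Z$. Since $m_\Theta(F\times\PP^1)=2m_\Theta(F)$, it vanishes on the ideal $(\LL-1)$.

If the canonical class is nef, quantum multiplication by a class of positive degree raises the degree. By \eqref{DW}, the generic theory then has a single primitive idempotent. Let $\Theta$ be the generic theory of $X$. We get $m_\Theta(Y)=m_\Theta(X)=1$. So the generic theory of $Y$ is conjugate to $\Theta$.
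\end{proof}

\section{Relations between L-equivalent threefolds}

We first recover the grading, which was lost in \S4. We then use the genus zero part of the theory to pass from algebra to analysis.

\subsection{Recovering the grading}\label{s51}

Let $X$ be a Calabi--Yau threefold. The class $\Omega^X_{g,n}(a_1,\dots,a_n)$ has degree
\begin{equation}\label{deg}
3g-3+\sum\deg a_i .
\end{equation}
For $R\in G$ and $a\in V_p$, put $R(z)a=\sum_jz^{p-j}(Ra)_j$, where $(\cdot)_j$ is the component in $V_j$. There is a unique $c$ with $\eta(a,b)=c\,\eta(R(z)a,R(-z)b)$. The action of $G$ in the introduction is $R^*\Omega=R(z)^*(c\cdot\Omega)$. It involves only even insertions, and it preserves \eqref{deg}.

Given an embedding $k_X\subset K$, we say that a theory on $H^*(X)\otimes K$ with the Poincar\'e pairing has \emph{leading part} $\Omega^X$ if it equals the GW classes of $X$ plus terms of degree larger than \eqref{deg}.

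\begin{lemm}\label{normal}
Let $t$ have coefficients in a ring of power series, and suppose that its components of excess $\le0$ have no constant term. Then $\Omega^{X,t}\sim\Omega'$, where $\Omega'$ has leading part $\Omega^X$ evaluated at $Q^\beta e^{s\cdot\beta}$, for some $H^2$-valued series $s$ without constant term.
\end{lemm}

\begin{proof}
By the string, divisor and dilaton equations, we may replace $t-z$ by $u^{-1}[e^{(s_0+s)/z}(t-z)]_+$, where $s_0\in H^0$ and $s\in H^2$. This changes $Q^\beta$ to $Q^\beta e^{s\cdot\beta}$ and introduces a factor $u^{2-2g-n}$. The factor is an equivalence $\sim$. By the formal implicit function theorem, we can choose $s_0,s,u$ so that the components of excess $\le0$ vanish. Each remaining insertion raises the degree.
\end{proof}

\begin{lemm}\label{graded}
Let $\Omega\sim\Omega'$ have leading parts $\Omega^X$ and $\Omega^Y$. Then $b_2(X)=b_2(Y)$, and $\Omega^Y=R^*\Omega^X$ for some $R\in G(K)$.
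\end{lemm}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of the even part of the algebra. By hard Lefschetz at $Q=0$, we have $\mathfrak m^p=\oplus_{j\ge p}V_j$. So the algebra isomorphism $R_0$ respects the filtrations by degree, and the numbers $b_2$ agree. The odd parts lie in a single degree.

Identify the two Frobenius algebras by $R_0$ and rescaling, so that $R=1+zr+z^2r_2+\cdots$. We claim that the coefficient of $z^k$ lowers the filtration by at most $k$. Only $k=1,2$ on the even part need proof.

Put $b(x,y)=\eta(rx,y)$, a symmetric form. The degree one part of $\Omega'_{0,4}-\Omega_{0,4}$ on $(a_1,\dots,a_4)$ is
$$\sum_ib\Bigl(a_i,\prod_{j\ne i}a_j\Bigr)-b(a_1a_2,a_3a_4)-b(a_1a_3,a_2a_4)-b(a_1a_4,a_2a_3).$$
For $h\in\mathfrak m$, both theories vanish on $(h,h,h,h^2)$, by \eqref{deg}. Since $h^4=0$, we get $-2b(h^2,h^3)=0$. For general $h$, the element $h^3$ spans $\mathfrak m^3$, and the squares $h^2$ span $\mathfrak m^2$. Hence $b(\mathfrak m^2,\mathfrak m^3)=0$. This says that $r\mathfrak m^2\subset\mathfrak m$ and $r\mathfrak m^3\subset\mathfrak m^2$. For $x\in\mathfrak m^3$, the symplectic condition then gives $2\eta(r_2x,x)=\eta(rx,rx)=0$. So $r_2\mathfrak m^3\subset\mathfrak m$, which proves the claim.

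Thus $R$ has no component of negative degree when $\deg z=1$. Its part of degree zero is symplectic, fixes $1$, and is constant on the odd part. Taking the terms of degree \eqref{deg} in $\Omega'=R^*(c\cdot\Omega)$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{main1}, the generic theories of $X$ and $Y$ satisfy $\sim$ over a common field. The substitution $Q^\beta\mapsto Q^\beta e^{s\cdot\beta}$ is injective on the Novikov ring. Apply Lemmas \ref{normal} and \ref{graded}.
\end{proof}

\subsection{The genus zero germ}

Let $\Lambda$ be in the $G$-orbit of $\Omega^X$. For $t=s+uz$, with $s\in V_1$ and $u\in V_0$ formal, put
$$\gamma_\Lambda(u,s)=\Bigl(-z+t+\sum_{n\ge2}\sum_\alpha\frac{\phi^\alpha}{n!}\int_{\Mbar_{0,n+1}}\Lambda_{0,n+1}\Bigl(\frac{\phi_\alpha}{-z-\psi},t(\psi),\dots,t(\psi)\Bigr)\Bigr)\Big|_{z=1}.$$
It parametrizes a formal submanifold of $V$ of dimension $\rho+1$. This is the part of degree one of Givental's Lagrangian cone of $\Lambda$. In genus zero, the graph sum acts on the cone linearly \cite{Gi2}. So $R\,\gamma_{R^*\Lambda}$ and $\gamma_\Lambda$ differ by a change of the coordinates $(u,s)$.

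Choose a basis $D_i$ of $H^2(X,\mathbb Z)$ modulo torsion consisting of ample classes. Let $Q_i$ be the corresponding variables, and let $\theta_i=Q_i\partial/\partial Q_i$. Let
$$\Phi=Q^{-D}M(Q),\qquad Q^{-D}=\exp\bigl(-\textstyle\sum D_i\log Q_i\bigr),$$
be the solution of $\theta_i\Phi=-\Phi\circ(D_i\star)$ with $M(0)=1$. The matrix $M-1$ raises the degree, and $M1=1+\sum N_{0,\beta}Q^\beta\beta$ modulo $V_3$. By the descendant--ancestor relation, and up to a change of coordinates,
\begin{equation}\label{germ}
\gamma_{\Omega^X}=-e^u\,\Phi(Q)^{-1}\Phi(Qe^s)\,1 .
\end{equation}

A vector $v(u,s)$ is \emph{tangent} to $\gamma$ if $v\wedge\partial_u\gamma\wedge\partial_{s_1}\gamma\wedge\cdots\wedge\partial_{s_\rho}\gamma=0$. We call $\Lambda$ \emph{rigid} if the only matrices $E$ with $E\gamma_\Lambda$ tangent to $\gamma_\Lambda$ are the scalars. Rigidity is unchanged by $G$ and by field extension.

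\begin{lemm}\label{rigid}
If $X$ is non-degenerate, then $\Omega^X$ is rigid.
\end{lemm}

\begin{proof}
Let $J=\Phi1$. By \eqref{germ}, the conditions on $E'=\Phi E\Phi^{-1}$ are the linear equation
$$E'J\wedge J\wedge\theta_1J\wedge\cdots\wedge\theta_\rho J=0$$
and the equations obtained by differentiating its coefficients repeatedly. The space of solutions is stable under the $\theta_i$, so it is spanned by constant matrices. Translating the $\log Q_i$ shows that the constant solutions are stable under the commuting nilpotent operators $\operatorname{ad}D_i$.

So if there is a non-zero trace-free solution, there is one that commutes with all $D_i$. Since $V$ is generated by $V_1$, it is the cup product with a class $\alpha_1+\alpha_2+\alpha_3$, $\alpha_p\in V_p$. Write $\theta_{\alpha_1}Q^\beta=(\alpha_1\cdot\beta)Q^\beta$. Tangency now reads
$$\theta_{\alpha_1}(M1)+(\alpha_2+\alpha_3)M1=0 .$$
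At $Q=0$ this gives $\alpha_2=\alpha_3=0$. The component in $V_2$ then gives $(\alpha_1\cdot\beta)N_{0,\beta}=0$ for all $\beta$. Hence $\alpha_1=0$.
\end{proof}

Let $\Omega^X$ be rigid, and work over an algebraically closed $K\supset k_X$. The stabilizer of $\Omega^X$ in $G$ has zero Lie algebra, so it is finite. By noetherianity, it is already the stabilizer of the classes with $2g-2+n\le n_0$, for some $n_0$. The orbit of this truncation is a locally closed subset of an affine space, of dimension $\dim G$. A general affine subspace of codimension $\dim G$, defined over $\CC$, meets it in a finite non-empty set.

We fix such a subspace, and call a member of the orbit \emph{normalized} if its truncation lies in the subspace. Then:
\begin{equation}\label{slice}
\parbox{0.86\textwidth}{There are finitely many normalized members, and at least one. If a member $\Lambda'$ of the orbit is defined over $K'\subset K$, then each normalized member is $R^*\Lambda'$ with $R$ algebraic over $K'$.}
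\end{equation}

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $K$ as in Theorem \ref{main2}, enlarged as needed. Let $\Lambda$ be a normalized member of the common orbit of $\Omega^X$ and $\Omega^Y$, and let $k_\Lambda$ be the field generated by its coefficients. By \eqref{slice}, $k_\Lambda$ is finitely generated, of transcendence degree at most $\rho$. Also by \eqref{slice}, for $Z=X,Y$ we have $\Lambda=R^*\Omega^Z$, with $R=R_Z$ algebraic over $k_Z$. The theory $\Lambda$ is rigid. We now treat the two cases alike, and write $Q$, $D_i$, $\Phi$, $M$ for the objects attached to $Z$.

Give the $Q_i$ positive weights that are independent over $\QQ$. A \emph{chart} is a system $x=(x_1,\dots,x_\rho)$ of monomials in $Q$, with rational exponents and positive weights, such that each $Q_i$ is a monomial in $x$ with non-negative integer exponents. Let $\cP$ be the union of the rings $\CC[[x]][(x_1\cdots x_\rho)^{-1}]$. It is an algebraically closed field \cite{AI}. So we may regard $R$ and $\Lambda$ as defined over $\cP$. Let $k$ be the algebraic closure of $k_\Lambda$ in $\cP$.

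\smallskip
\emph{Step 1: the connection is algebraic.}
Put $\Psi=\Phi R\,(\det R)^{-1/\dim V}$. For a derivation $\partial\in\oplus_i\cP\theta_i$, let $E(\partial)=\Psi^{-1}\partial\Psi$. This is a trace-free matrix over $\cP$. We have
\begin{equation}\label{tang}
\partial\gamma_\Lambda+E(\partial)\gamma_\Lambda\ \text{ is tangent to }\gamma_\Lambda .
\end{equation}
Indeed, this is clear from \eqref{germ} when $R=1$. It is preserved by a change of frame and by a change of the coordinates $(u,s)$.

Suppose that $\partial=\sum c_i\theta_i$ kills $k$. By \eqref{tang} and rigidity, $E(\partial)=0$. But $E(\partial)1=-R^{-1}\sum c_iD_i$ modulo $V_0$, so $\partial=0$. Hence restriction from $\oplus\cP\theta_i$ to $\operatorname{Der}_\CC(k,\cP)$ is injective. By dimension it is bijective, and $k$ has transcendence degree $\rho$.

For a derivation $\partial$ of $k_\Lambda$, the matrix $E(\partial)$ is the unique trace-free solution of the linear system \eqref{tang}, whose coefficients lie in $k_\Lambda$. So $E$ is a matrix of rational $1$-forms over $k_\Lambda$. It depends only on $\Lambda$, and is the same for $X$ and $Y$.

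\smallskip
\emph{Step 2: algebraic coordinates.}
The leading exponents of non-zero elements of $k$ form a subspace of $\QQ^\rho$. Choose $y_1,\dots,y_r\in k$ whose leading exponents are a basis of it. Add monomials $y_{r+1},\dots,y_\rho$ to obtain a basis of $\QQ^\rho$.

Every element of $\cP$ can be expanded in the $y_i$, with finitely many terms below any given weight. For an element of $k$, the leading term is a monomial in $y_1,\dots,y_r$, and so lies in $k$. Subtracting terms one at a time, we see that the expansion involves only $y_1,\dots,y_r$. If $r<\rho$, then $\partial/\partial y_\rho$ kills $k$, contrary to Step 1. So $r=\rho$, and we may take $y_i\in k$ with leading term $Q_i$.

Choose a chart $x$ in which the $y_i/Q_i$ are unit power series, and whose ring contains the entries of $R$ and $(\det R)^{\pm1/\dim V}$. Let $\xi_j$ be the same monomials in $y$ as the $x_j$ are in $Q$. Then $\xi_j\in k$, each $\xi_j/x_j$ is a unit, and $\CC[[\xi]]=\CC[[x]]$. The coefficients of $\Lambda$ and the entries of $E(\xi_j\partial/\partial\xi_j)$ lie in $\CC[[\xi]][(\xi_1\cdots\xi_\rho)^{-1}]$. They are algebraic over $\CC(\xi)$, and therefore convergent.

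\smallskip
\emph{Step 3: convergence.}
Write $\Psi=y^{-D}\Psi_0$. The matrix $\Psi_0$ has entries in the same ring, and has determinant $1$. Restrict it to a line through the origin with direction in $(\CC^*)^\rho$. There it is a formal gauge transformation between a convergent differential system and a Fuchsian system with constant coefficients. So the first system is regular singular, and $\Psi_0$ converges on the line.

A power series that converges on an open set of lines is convergent, by Baire's theorem applied to its homogeneous parts. Thus $\Psi_0$ converges.

Now $\Psi_0$ is the product of the unipotent, degree raising matrix $y^DQ^{-D}M$ and a scalar multiple of $R$. Such a block triangular factorization is unique, and its factors are rational in the entries of $\Psi_0$. Since $R1=1$, the matrix $R$ converges. The $V_1$-component of $y^DQ^{-D}M1$ is $\sum D_i\log(y_i/Q_i)$, so the change of variables between $\xi$ and $x$ converges. Hence $\Omega^Z=(R^{-1})^*\Lambda$ converges in $x$. A power series in $Q$ that converges absolutely at a point of $(\CC^*)^\rho$ converges near $Q=0$.

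\smallskip
\emph{Step 4: continuation.}
Let $B$ be a smooth variety with function field $k_\Lambda$ on which $E$ is regular. The convergent expansions of generators of $k_\Lambda$ define $\pi_Z$ on the complement of a hypersurface in a polydisc in $x$. By Step 1, $\pi_Z$ is generically a local biholomorphism. Restricting to a suitable sector gives $U_Z$, and proves (1).

The solution $\Psi$ of $d\Psi=\Psi E$ continues along every path in $B$. By the same factorization, $\Phi$ and $R$ are rational in the entries of $\Psi$. So is $-\sum D_i\log Q_i$, which is the $V_1$-component of $\Phi1$. This proves (2).
\end{proof}

Along a path from $U_X$ to $U_Y$, the two solutions $\Psi$ differ by a constant matrix, which preserves the skew form up to a scalar. So the transformation between the two theories is the one determined by this matrix and the genus zero invariants.

\subsection{A Fano master space}

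\begin{proof}[Proof of Theorem \ref{main4}]
Let $X=(s=0)\subset Z$, where $s$ is a section of $\cE$, and let $r\ge2$ be the rank of $\cE$. Let $s_1,\dots,s_l$ generate $\cE(-H)$. Since $\cE$ is ample, $H_2(X)\cong H_2(Z)$ by Sommese's theorem \cite[Theorem 7.1.1]{La}. In particular $c_1(\cE)=c_1(Z)$ numerically.

Take $\PP^{rl}$ with coordinates $y_0$ and $y_{ak}$ ($a\le r$, $k\le l$), and hyperplane class $h$. Over $Z\times\PP^{rl}$, form the projective bundle of quotients of $\cO(h)^{\oplus r}\oplus\cO(H)$. Its tautological class $\zeta$ is nef and relatively ample. Its fiber coordinates $e_1,\dots,e_r$ have class $\zeta-h$, and its last coordinate $v$ has class $\zeta-H$. Let $W$ be the zero locus of the section
$$v\,s-\sum_{a,k}e_a\,y_{ak}\,s_k\quad\text{of}\quad\cE(\zeta-H).$$
Where some $e_a\neq0$, the derivative in the $y_{ak}$ is surjective. Where all $e_a=0$, we have $v\ne0$ and $s=0$, and $ds$ is surjective. So $W$ is smooth. By adjunction,
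$$c_1(W)=(r-1)H+(rl+1-r)h+\zeta,$$
which is ample.

Let $\CC^*$ scale $y_0$. The locus where all $y_{ak}$ and $e_a$ vanish is a fixed copy of $Z$, with normal weights $\pm1$. It meets $W$ in $X$. So $X$ is a fixed component of $W$, and $H_2(X)\to H_2(W)$ is injective.

We keep all Novikov variables $q$ of $W$, and set $t=0$. Since $W$ is Fano, only finitely many curve classes contribute to each $\Omega^{W,0}_{g,n}$. So $\Omega^{W,0}$ is defined over the finitely generated field $k_0=\CC(q,\lambda)$.

By Propositions \ref{loc} and \ref{qrr} and Lemma \ref{normal}, the primitive idempotent $e_X$ carries a theory which, up to $\sim$, has leading part $\Omega^X$. Here $k_X$ is embedded in the fraction field of $\CC(\lambda)[[q]]$ by sending $Q^\beta$ to $q^\beta$ times a unit. Let $K$ be an algebraically closed field containing this fraction field. Let $k_1$ be a finite extension of $k_0$ over which $e_X$ is defined, and let $\Lambda$ be a normalized member of the orbit of $\Omega^X$.

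An automorphism $\sigma$ of $K$ over $k_1$ fixes $\Omega^{W,0}$ and $e_X$. By Corollary \ref{add} and Lemma \ref{graded}, $\sigma(\Omega^X)$ lies in the orbit of $\Omega^X$, after a field extension. So $\sigma(\Lambda)$ is again normalized. By \eqref{slice}, $\Lambda$ has finitely many conjugates over $k_1$. Its coefficients therefore lie in one finite extension of $k_1$, and generate a finitely generated field.

These coefficients are also algebraic over $k_X$. By the chain rule, their differentials with respect to $(q,\lambda)$ lie in the span of the $\rho$ forms $d\log Q_i$. Algebraically independent elements of $\bar k_0$ have independent differentials. So the transcendence degree is at most $\rho$.
\end{proof}

\subsection{Genus one fibrations}\label{s55}

Let $\mathcal V$ be a bundle of rank $5$ on a smooth projective surface $\Sigma$, and let $\mathcal A\subset\wedge^2\mathcal V^\vee$ be a subbundle of rank $5$. Let $X\subset\Gr(2,\mathcal V)$ be the locus of planes isotropic for all of $\mathcal A$. Let $Y\subset\PP(\mathcal A)$ be the locus of forms of rank $2$. We consider the cases in which both are Calabi--Yau threefolds; see \cite{In,KSS} for examples.

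\begin{proof}[Proof of Corollary \ref{five}]
We recall the count of \cite{SZ}. Let $I$ be the variety of pairs consisting of a plane and a point of $\PP(\mathcal A)$ vanishing on it. Over $\Gr(2,\mathcal V)$ its fibers are $\PP^3$, and they jump to $\PP^4$ over $X$. Over $\PP(\mathcal A)$ its fibers are hyperplane sections of $\Gr(2,5)$, of class $(1+\LL^2)[\PP^3]$, and their class jumps by $\LL^4$ over $Y$. Both maps are piecewise trivial. Since $[\Gr(2,5)]=(1+\LL^2)[\PP^4]$, we get $\LL^4([X]-[Y])=0$.

Now take $\Sigma=\PP^2$, $\mathcal V$ trivial and $\mathcal A=\cO^{\oplus2}\oplus\cO(-1)^{\oplus3}$, embedded generically. Then $X$ and $Y$ are Calabi--Yau threefolds \cite{In,KSS}. The threefold $X$ is cut out by $\cO(1,1)^{\oplus3}$ in $Z_5\times\PP^2$, where $Z_5$ is the quintic del Pezzo fourfold. By Theorem \ref{main4}, it remains to check that $X$ is non-degenerate.

For the class of a line in $\PP^2$, the invariant is
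$$\int_{Z_5\times\check\PP^2}(h^2+h\sigma+\sigma^2)^3=30,$$
where $h$ and $\sigma$ are the hyperplane classes. For the class of a line in $Z_5$, it is $3c_2^2+3c_1^2c_2$, evaluated on the space of lines of $Z_5$. Here the $c_i$ are the Chern classes of the dual tautological bundle. We have $c_2^2=10$, the number of lines on a quintic del Pezzo surface. The number $c_1^2c_2$ is the degree of the surface of lines on a quintic del Pezzo threefold, which is positive. So both invariants are non-zero.
\end{proof}

The same argument applies to the Grassmannian and Pfaffian threefolds of \cite{HK}. They are L-equivalent by \cite{Ma}. The first is cut out by $\cO(1)^{\oplus7}$ in $\Gr(2,7)$, and has $N_{0,1}=196$.

\subsection{Beyond L-equivalence}

We close with two questions.
\begin{enumerate}
\item Does Theorem \ref{main2} hold for all derived equivalent Calabi--Yau threefolds? For simply connected ones it would follow from the threefold case of the conjecture in \cite{KS}. The Reye congruence and the double quintic symmetroid \cite{HT} are a test case outside that conjecture.
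\item For the fibrations in Corollary \ref{five}, is the constant matrix relating the two solutions $\Psi$ induced by the Fourier--Mukai equivalence, for a suitable path? Our argument does not single out a path.
\end{enumerate}

\begin{thebibliography}{KKPY}

\bibitem[AI]{AI} F.~Aroca, G.~Ilardi, \emph{A family of algebraically closed fields containing polynomials in several variables}, Comm. Algebra 37 (2009).

\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri, C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

\bibitem[Bi]{Bi} F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004).

\bibitem[Bo]{Bo} L.~Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. 27 (2018).

\bibitem[CGL]{CGL} H.-L.~Chang, S.~Guo, J.~Li, \emph{Polynomial structure of Gromov--Witten potential of quintic 3-folds}, Ann. of Math. 194 (2021).

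\bibitem[CLLL]{CLLL} H.-L.~Chang, J.~Li, W.-P.~Li, C.-C.~M.~Liu, \emph{An effective theory of GW and FJRW invariants of quintics Calabi--Yau manifolds}, arXiv:1603.06184.

\bibitem[CG]{CG} T.~Coates, A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem[CGT]{CGT} T.~Coates, A.~Givental, H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.

\bibitem[DW]{DW} R.~Dijkgraaf, E.~Witten, \emph{Mean field theory, topological field theory, and multi-matrix models}, Nuclear Phys. B 342 (1990).

\bibitem[Gi1]{Gi1} A.~Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).

\bibitem[Gi2]{Gi2} A.~Givental, \emph{Symplectic geometry of Frobenius structures}, in: Frobenius manifolds, Vieweg, 2004.

\bibitem[GP]{GP} T.~Graber, R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

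\bibitem[HK]{HK} S.~Hosono, Y.~Konishi, \emph{Higher genus Gromov--Witten invariants of the Grassmannian, and the Pfaffian Calabi--Yau threefolds}, arXiv:0704.2928.

\bibitem[HT]{HT} S.~Hosono, H.~Takagi, \emph{Double quintic symmetroids, Reye congruences, and their derived equivalence}, arXiv:1302.5883.

\bibitem[In]{In} D.~Inoue, \emph{Calabi--Yau 3-folds from projective joins of del Pezzo manifolds}, arXiv:1902.10040.

\bibitem[Ir1]{Ir1} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017), arXiv:1411.6840.

\bibitem[Ir2]{Ir2} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[IK]{IK} H.~Iritani, Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem[KR]{KR} M.~Kapustka, M.~Rampazzo, \emph{Torelli problem for Calabi--Yau threefolds with GLSM description}, arXiv:1711.10231.

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

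\bibitem[KSS]{KSS} J.~Knapp, E.~Scheidegger, T.~Schimannek, \emph{On genus one fibered Calabi--Yau threefolds with 5-sections}, arXiv:2107.05647.

\bibitem[KM]{KM} M.~Kontsevich, Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem[KS]{KS} A.~Kuznetsov, E.~Shinder, \emph{Grothendieck ring of varieties, D- and L-equivalence, and families of quadrics}, arXiv:1612.07193.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LY]{LY} S.~Lee, S.~Yun, \emph{Blow-up formulas of Gromov--Witten invariants and virtual cycles under positivity conditions}, arXiv:2609.14553.

\bibitem[Ma]{Ma} N.~Martin, \emph{The class of the affine line is a zero divisor in the Grothendieck ring: an improvement}, C. R. Math. Acad. Sci. Paris 354 (2016).

\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).

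\bibitem[Ro]{Ro} E.~R\o dland, \emph{The Pfaffian Calabi--Yau, its mirror, and their link to the Grassmannian $G(2,7)$}, Compos. Math. 122 (2000).

\bibitem[SZ]{SZ} E.~Shinder, Z.~Zhang, \emph{L-equivalence for degree five elliptic curves, elliptic fibrations and K3 surfaces}, Bull. Lond. Math. Soc. 52 (2020).

\bibitem[Tj]{Tj} E.~Tj\o tta, \emph{Quantum cohomology of a Pfaffian Calabi--Yau variety: verifying mirror symmetry predictions}, arXiv:math/9906119.

\end{thebibliography}

\end{document}
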